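\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Hypergeometric families without exceptional fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fibres with extra cycles in two classical families: cyclic covers of the line with moving branch points, and the motives attached to ${}_mF_{m-1}$. For almost all rational exponents we show that there are no such fibres. In the first family the Hodge locus is empty. In the second the same holds for motivated cycles, which proves a strong form of the motivic Zilber--Pink conjecture for families that are not of Shimura type.
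\end{abstract}

\maketitle

\section{Introduction}

Let $f_1,\dots,f_n$ be pairwise non-proportional linear forms on $\C^{s+1}$, $s\ge1$, and let $U\subset\PP^s$ be the complement of their zeros. We always assume that this arrangement is irreducible: the forms span the dual space, and they cannot be split into two nonempty sets with independent spans. A {\bf datum} is a pair $(d,a)$, where the entries of $a\in(\Z/d)^n$ have sum zero and generate $\Z/d$. It defines a cyclic cover
\[
Y\to U,\qquad y^d=\prod_{i<n}(f_i/f_n)^{a_i}.
\]
Let $H\subset H^s(Y,\Q)$ be the part on which $\mu_d$ acts by faithful characters. It is a vector space over $E=\Q(\zeta_d)$. Under condition (i) below it has dimension $m=|\chi(U)|$, and it is the realisation of a pure motive in the sense of Andr\'e \cite{An}. We write $G$ for the identity component of its motivic Galois group. This is a reductive $\Q$-group containing the Mumford--Tate group of $H$. By $\SU$ we denote the $\Q$-group of $E$-linear automorphisms of $H$ of determinant one that preserve the intersection form.

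Two families of arrangements are classical.
\begin{itemize}
\item[(DM)] Here $s=1$, $n\ge4$ and $m=n-2$, and the $n$ points move on the line. Then $H=H^1(P,\Q)$, where the Prym variety $P$ is the primitive part of the Jacobian of the cover. These are the families of Deligne and Mostow \cite{DM}.
\item[(HG)] Here $s=m-1\ge1$ and $n=2m$. In coordinates $u_1,\dots,u_m$ we take $f_{2j-1}=u_j$ and $f_{2j}=u_{j+1}-u_j$, where $u_{m+1}=u_1/z$ and $z\ne0,1$. These are the hypergeometric motives, whose periods are the functions ${}_mF_{m-1}(z)$.
\end{itemize}
In both cases the connected monodromy group is semisimple, so it lies in $\SU$. We call a fibre {\bf exceptional} if $G$ does not contain this group. These are the fibres with more motivated cycles than the general one, see \cite[\S5]{An}. If $G$ is replaced by the Mumford--Tate group, one obtains the {\bf Hodge locus}. It contains the exceptional fibres, and the Hodge conjecture implies that it contains nothing else.

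The Zilber--Pink conjecture, in the form of \cite[Conjectures 2.5 and 3.5]{BKU}, predicts that such fibres are not Zariski dense unless a dimension count makes them typical, and that they are never Zariski dense in level at least three. The part concerning positive-dimensional components is treated in \cite{BKU}; the difficulty lies in the isolated points. For Shimura varieties a proof has just been announced \cite{OA}. It concerns (DM), where it gives non-density for one datum at a time, but not (HG) with $m\ge3$. For general families it is known that the algebraic Hodge generic points are dense \cite{BBU}, that over a curve there are only finitely many exceptional points of bounded degree \cite{CT}, and that jumps of the Picard number are $p$-adically nowhere dense \cite{MP}. None of this excludes infinitely many exceptional algebraic values of $z$.

We determine the exceptional fibres for almost all data. Let $p$ be a prime dividing $d$, and write $d=qe$ with $q$ a power of $p$ and $p\nmid e$. We call $(d,a)$ {\bf $N$-generic at $p$} if
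\begin{itemize}
\item[(i)] $\sum_{i\in I}a_i\not\equiv0\pmod p$ for every nonempty proper subset $I\subset\{1,\dots,n\}$;
\item[(ii)] no nonzero linear or quadratic form with integer coefficients of size at most $N$ vanishes modulo $e$ at $(a_1,\dots,a_{n-1})$.
\end{itemize}

\begin{theorem}\label{thm:main}
For every $n\ge4$ and every prime $p$ there is $N=N(n,p)$ such that the following holds for all data that are $N$-generic at $p$.
\begin{enumerate}
\item In the family {\rm(HG)}, $G$ contains $\SU$ for every $z\in\C\setminus\{0,1\}$. Thus there is no exceptional fibre.
\item In the family {\rm(DM)}, the Mumford--Tate group of every fibre contains $\SU$. Thus the Hodge locus is empty. Every $P$ is simple, with endomorphism ring $\Z[\zeta_d]$.
\end{enumerate}
\end{theorem}

For each $n$ this covers a set of data of density one, see Lemma \ref{lem:density}. The theorem is deduced from a statement that is uniform over all arrangements.

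\begin{theorem}\label{thm:irred}
For every $n$ and $p$ there is $N$ such that, for every datum that is $N$-generic at $p$ and every irreducible arrangement of $n$ hyperplanes, $G$ acts irreducibly on each eigenspace of $\mu_d$ in $H\otimes\C$.
\end{theorem}

Some limits should be stated. Part (1) concerns motivated cycles, which include algebraic ones; we prove nothing about other Hodge classes in (HG). The degree $d$ must have a prime factor that is small compared with $d$, so prime degrees are not covered. Some genericity is necessary, since equal exponents allow covers with extra automorphisms.

For individual curves, conclusions like (2) were obtained by Zarhin \cite{Za} and Xue--Zarhin \cite{XZ}, under the assumption that the branch points have a large Galois group. Playing Frobenius against the Hodge filtration goes back to Dwork--Ogus \cite{DO}, and Moonen \cite{Mo} used it to decide which families (DM) are themselves special. The eigenspaces of the cyclic covers of one fixed curve are studied $p$-adically in \cite{MW}. Our fibres may be arbitrarily ramified and degenerate at $p$. To handle them we take $p$ dividing $d$, so that the cohomology concentrates near the critical points of $\prod f_i^{a_i}$. For curves this is familiar from the stable reduction of $p$-cyclic covers, see \cite{Ma}.

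Section \ref{sec:prelim} collects the facts on Hodge numbers and shows that irreducibility forces the group to be large. Section \ref{sec:irred} contains the $p$-adic argument and the proofs of both theorems.

\section{Preliminaries and first reductions}\label{sec:prelim}

From now on condition (i) is assumed. We put $r=n-1$, use affine coordinates $x_1,\dots,x_s$ in which $f_n=1$, and write $dx=dx_1\cdots dx_s$. For a unit $k$ modulo $d$, let $H_k\subset H\otimes\C$ be the eigenspace spanned by the forms $y^{-k}F\,dx$ with $F$ regular on $U$. The group $\operatorname{Aut}(\C)$ permutes the $H_k$ transitively, multiplying the indices by units. Let $\overline Y$ be a smooth projective equivariant compactification of $Y$ with normal crossings. The first lemma is well known, see \cite{ESV,OT}.

\begin{lemma}\label{lem:dim}
Each $H_k$ has dimension $m$, and $H$ is a quotient of $H^s(\overline Y,\Q)$. The intersection form makes $H_k$ dual to $H_{-k}$. If $\alpha\in\Z^n$ has sum zero and no nonempty proper subsum is zero, then $\sum\alpha_i\,df_i/f_i$ has exactly $m$ zeros on $U$, counted with multiplicity.
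\end{lemma}

\begin{proof}
Blowing up all intersections of the hyperplanes gives a compactification of $U$ with normal crossings. Each boundary component corresponds to a nonempty proper set $I$ of forms. The monodromy around it of the local system belonging to $k$ is $\exp(\pm2\pi ik\sum_Ia_i/d)\ne1$. Hence the ordinary and compactly supported cohomology of this local system agree. As $U$ is affine, both are concentrated in degree $s$, and the assertions on $H$ follow. The logarithmic form has residue $\sum_I\alpha_i\ne0$, so as a section of $\Omega^1(\log)$ it has no zero on the boundary. Its zero scheme is therefore finite, of length $c_s(\Omega^1(\log))=m$.
\end{proof}

The kernel of $H^s(\overline Y)\to H^s(Y)$ is a sum of Gysin images, so $H$ does come from a motive. Let $\rk I$ be the rank of $\{f_i:i\in I\}$, and put
\[
\Omega=\Big\{\theta\in\R^n:\ \sum_{i=1}^n\theta_i=s+1,\ \ \sum_{i\in I}\theta_i<\rk I\text{ for all nonempty proper }I\Big\}.
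\]
Both $\Omega$ and $m$ depend only on the rank function, for which there are finitely many possibilities once $n$ is given.

\begin{lemma}\label{lem:line}
The set $\Omega$ is nonempty. If $\theta\in\Omega$ and $\theta\equiv ka/d \pmod{\Z^n}$, then $H_k^{s,0}$ is the line spanned by $\omega=\prod_{i<n}f_i^{-\theta_i}dx$.
\end{lemma}

\begin{proof}
The average of the indicator vectors of all bases among the $f_i$ lies in $\Omega$, because equality for some $I$ would split the arrangement. The inequalities imply $0<\theta_i<1$. The holomorphic $s$-forms on $\overline Y$ are the square integrable ones on $Y$. Along the boundary component belonging to $I$, the form $\omega$ has order $\rk I-1-\sum_I\theta_i>-1$, so it is square integrable. If $F\omega$ is square integrable, then $F$ has no pole along any of the $n$ hyperplanes, so it is constant.
\end{proof}

\begin{lemma}\label{lem:equi}
For every $\epsilon>0$ there is $N$ with the following property. If $\beta\in(\Z/e)^r$ satisfies no nontrivial linear relation with coefficients of size at most $N$, then every open cube of side $\epsilon$ in $(\R/\Z)^r$ contains a point $k\beta/e$ with $k$ a unit.
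\end{lemma}

\begin{proof}
The average of a character $\kappa$ over these points is $\mu(o)/\varphi(o)$, where $o$ is the order of $\kappa(\beta/e)$. For fixed nontrivial $\kappa$ this order tends to infinity with $N$. Now apply Weyl's criterion.
\end{proof}

\begin{lemma}\label{lem:density}
Fix $n\ge4$, any function $N(p)$, and $\epsilon>0$. For all $d$ outside a set of upper density at most $\epsilon$, all but a proportion $3\epsilon$ of the data of degree $d$ are $N(p)$-generic at some $p$.
\end{lemma}

\begin{proof}
Since $\sum1/p$ diverges, there is a finite set of primes $p>2^n/\epsilon$ such that every $d$ outside a set of density at most $\epsilon$ is divisible exactly once by one of them. For such $d$ and $p$, condition (i) excludes a proportion at most $\epsilon$ of $(\Z/d)^r$. The proportion excluded by (ii) tends to zero as $d\to\infty$. Indeed, the proportion of zeros modulo $e$ of a fixed nonzero polynomial is multiplicative in $e$, and it tends to zero along prime powers. Finally, more than half of all vectors generate $\Z/d$.
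\end{proof}

In the rest of this section we consider only (DM) and (HG). Let $\T\subset(\R/\Z)^n$ be the torus of vectors with sum zero. We define a set $\mathcal X$ of characters of $\T$. For (DM) it consists of the coordinates $\theta_i$. For (HG) it consists of the sums $\theta_{i+1}+\dots+\theta_j$ with $1\le i<j\le n$ and $j-i$ odd. These characters are primitive, pairwise non-proportional, and generate the character group. Their kernels will be called walls.

\begin{lemma}\label{lem:walls}
There is a locally constant function $\Sigma$ on the complement of the walls such that
\[
\Sigma(ka/d)=\sum_j\big(\dim H_k^{j,s-j}\big)^2
\]
for all data and all $k$. Every wall has a nonempty open piece with $\Sigma=m^2$ on one side and $\Sigma=(m-1)^2+1$ on the other.
\end{lemma}

\begin{proof}
Put $\theta=ka/d$. For (DM) the Chevalley--Weil formula gives $\dim H_k^{1,0}=\sum\langle\theta_i\rangle-1$, where $\langle\cdot\rangle$ is the fractional part. On the wall $\theta_i=0$, take the piece where the other fractional parts are positive with sum one.

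For (HG) put $b_j=a_1+\dots+a_j$ and $\xi_j=u_j/u_{j+1}$. Then $Y$ is given by
\[
\xi_1\cdots\xi_m=z,\qquad y^d=\prod_j\xi_j^{\,b_{2j-1}}(1-\xi_j)^{b_{2j}-b_{2j-1}}.
\]
So $H_k$ is the fibre of a convolution of $m$ local systems of rank one. This is the irreducible hypergeometric local system whose exponents at $0$ and $\infty$ are, up to sign, the points $\theta_1+\dots+\theta_j\in\R/\Z$ with $j$ odd and with $j$ even \cite[Chapter 5]{Ka}. Its Hodge numbers are given by \cite[Theorem 1]{Fe}, as follows. Go once round the circle, and label each even point by the number of odd points passed minus the number of even points passed. Up to shift and reversal, the Hodge numbers are the multiplicities of the labels. They change only when an odd point meets an even one, that is, on a wall. If the two sets interlace, the only Hodge number is $m$. After two neighbours are exchanged, the numbers are $m-1$ and $1$. Any odd point and any even point can be made neighbours in this way.
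\end{proof}

\begin{lemma}\label{lem:rigid}
Let $(d,a)$ be $N$-generic at some prime, with $N$ large in terms of $n$. If $c$ is a unit and $\Sigma(cka/d)=\Sigma(ka/d)$ for all units $k$, then $c=\pm1$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $N\to\infty$, and put $x=(a/d,ca/d)\in\T^2$. After passing to a subsequence, the value at $x$ of each character of $\T^2$ is either eventually constant or has order tending to infinity. The characters of the first kind form a saturated subgroup. Its annihilator is a subtorus $\Gamma$, and $x$ eventually lies in a fixed torsion coset $Z$ of $\Gamma$. By (ii), $\Gamma$ projects onto both factors. The computation in Lemma \ref{lem:equi} shows that any limit of the uniform measures on the unit multiples $kx$ is $\Gamma$-invariant. It gives positive mass to $Z$, since the points $kx$ are spread equally over the finitely many cosets $kZ$. So every nonempty open subset of $Z$ eventually contains some $kx$. Hence $\Sigma(\theta)=\Sigma(\theta')$ for all $(\theta,\theta')\in Z$ off the walls.

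For $\kappa\in\mathcal X$, let $Z_\kappa$ and $Z'_\kappa$ be the subsets of $Z$ where $\kappa(\theta)=0$ and $\kappa(\theta')=0$, respectively. Each component of $Z_\kappa$ projects onto the wall of $\kappa$. By Lemma \ref{lem:walls}, $\Sigma(\theta)$ jumps along an open piece of this component, so the component lies in some $Z'_{\kappa'}$. Then $\kappa(\theta)$ and $\kappa'(\theta')$ are proportional on $\Gamma$, which determines $\kappa'\in\mathcal X$. Thus $Z_\kappa\subset Z'_{\kappa'}$, and by symmetry equality holds. Two characters of $\Gamma$ with the same kernel agree up to sign. Taking a base point in $Z_\kappa$, we get $\kappa'(\theta')=\epsilon_\kappa\kappa(\theta)$ on $Z$, with $\epsilon_\kappa=\pm1$. In particular
\[
c\,\kappa'(a)\equiv\epsilon_\kappa\,\kappa(a)\pmod d .
\]
For distinct $\kappa_1,\kappa_2\in\mathcal X$, the quadratic form $\epsilon_{\kappa_1}\kappa_1\kappa_2'-\epsilon_{\kappa_2}\kappa_2\kappa_1'$ therefore vanishes at $a$. By (ii) it is the zero form. Unique factorisation gives $\kappa_i'=\kappa_i$ and $\epsilon_{\kappa_1}=\epsilon_{\kappa_2}$. Since the $\kappa(a)$ generate $\Z/d$, we obtain $c=\pm1$, a contradiction.
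\end{proof}

The next argument follows Serre \cite{Se} and Ribet \cite{Ri}.

\begin{proposition}\label{prop:big}
Let $(d,a)$ be $N$-generic at some prime, with $N$ large in terms of $n$. Let $G'\subset G$ be a connected reductive $\Q$-subgroup that contains the Mumford--Tate group and acts irreducibly on each $H_k$. Then $G'\supset\SU$.
\end{proposition}

\begin{proof}
The derived group of $G'$ lies in $\SU$, and $\SU_\C=\prod\mathrm{SL}(H_k)$, with $k$ running through the units modulo sign. The Lie algebra $\mathfrak g$ of $G'_\C$ contains the operator $\mathbf h$ that acts by $j$ on $H^{j,s-j}$.

By Lemmas \ref{lem:equi} and \ref{lem:walls}, some $H_k$ has Hodge decomposition $H'\oplus H''$ with $\dim H'=1$. Under $\operatorname{ad}\mathbf h$ the image of $\mathfrak g$ in $\mathfrak{gl}(H_k)$ splits as $\mathfrak g^-\oplus\mathfrak g^0\oplus\mathfrak g^+$, with $\mathfrak g^-\subset\Hom(H',H'')$ and $\mathfrak g^+\subset\Hom(H'',H')$. The subspace $H'+\mathfrak g^-H'$ is stable under $\mathfrak g$, so $\mathfrak g^-=\Hom(H',H'')$. Dually $\mathfrak g^+=\Hom(H'',H')$. These two spaces generate $\fsl(H_k)$. Applying $\operatorname{Aut}(\C)$, we see that for every $k$ a simple ideal $\mathfrak a_k\subset\mathfrak g$ maps isomorphically to $\fsl(H_k)$, while the other simple ideals act trivially.

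Suppose that $\mathfrak a_k=\mathfrak a_{ck}$ for one $k$, and hence by conjugation for all $k$. The kernel of $\operatorname{ad}\mathbf h$ on $\mathfrak a_k$ has dimension $\Sigma(ka/d)-1$, so Lemma \ref{lem:rigid} gives $c=\pm1$. The ideals belonging to different factors of $\SU_\C$ are therefore distinct, which proves the claim.
\end{proof}

\section{Irreducibility for all arrangements}\label{sec:irred}

We fix an irreducible arrangement, a datum satisfying (i), and a field isomorphism $\C\cong\C_p$. Let $\OO$, $\mm$ and $\F$ be the valuation ring of $\C_p$, its maximal ideal and its residue field. Reduction is denoted by a bar. We normalise $\val p=1$ and choose compatible powers $p^\lambda$, $\lambda\in\Q$. Let $\sigma$ be an isometric automorphism of $\C_p$ that lifts the Frobenius of $\F$ and fixes $\mu_q$. It exists because $\Q_p(\mu_q)$ is totally ramified. It raises roots of unity of order prime to $p$ to the $p$-th power.

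\subsection{Frobenius}

We need one deep result, due to Colmez and Nizio{\l} \cite[Theorem 1.1 and \S5]{CN} and based on work of Grosse-Kl\"onne \cite{GK}. A dagger variety is a rigid variety with overconvergent functions. A smooth projective variety may be regarded as one without changing its de Rham cohomology.

\begin{theorem}\label{thm:HK}
To each quasi-compact smooth dagger variety $X$ over $\C_p$ are attached a finite-dimensional graded algebra $H^*_{\mathrm{HK}}(X)$ over $\Q_p^{\mathrm{nr}}$, a Frobenius-semilinear endomorphism $\phi$ of it, and an isomorphism of algebras $H^*_{\mathrm{HK}}(X)\otimes\C_p\cong H^*_{\dR}(X)$. All of these are functorial in $X$. For $X=\PP^1$ one recovers crystalline cohomology.
\end{theorem}

We obtain a $\sigma$-semilinear ring endomorphism $\Phi=\phi\otimes\sigma$ of $H^*_{\dR}(X)$ that commutes with all pull-backs. Identify $H\otimes\C$ with the de Rham realisation of our motive, and let $\mathcal R$ be the algebra of its endomorphisms that commute with $G$ and $\mu_d$.

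\begin{lemma}\label{lem:motivic}
The operator $\Phi$ induces a bijection of $H\otimes\C$, and $\Phi\mathcal R\Phi^{-1}=\mathcal R$. The elements of $\mathcal R$ preserve each $H_k^{s,0}$.
\end{lemma}

\begin{proof}
The operator $\Phi$ multiplies the hyperplane class of a projective space by $p$. Let $X$ be smooth and projective. A finite map to $\PP^{\dim X}$ shows that $\int\Phi\xi=p^{\dim X}\sigma(\int\xi)$. By Poincar\'e duality, $\Phi$ is bijective and commutes with push-forward up to the power of $p$ given by the shift in degree. By resolution of singularities, it multiplies algebraic classes of codimension $j$ by $p^j$. In the same sense it commutes with Lefschetz operators and their inverses. Motivated classes are built from algebraic classes by these operations and cup products, so they too are multiplied by $p^j$. Thus motivated correspondences of degree zero commute with $\Phi$.

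Since Andr\'e's category is semisimple, it follows that $\Phi$ preserves the realisation of every submotive. This gives the first assertion. The algebra $\mathcal R$ is defined over $\Q$ and is stable under the full motivic Galois group, in which $G$ is normal. Hence it comes from a submotive of $H^\vee\otimes H\cong(H\otimes H)(s)$, on which $\Phi$ acts by conjugation up to a power of $p$. Finally, $\mathcal R$ commutes with the Mumford--Tate group.
\end{proof}

\subsection{Localisation at the critical points}

Represent the $a_i$ by integers and write
\[
-a_i/d=\alpha_i/q+\beta_i/e\qquad(i\le r)
\]
with $\alpha_i,\beta_i\in\Z$. Put $\alpha_n=-\sum_{i\le r}\alpha_i$. By (i), no nonempty proper subsum of $\alpha$ is divisible by $p$. The cover $Y$ is the fibre product of the covers
\[
v^q=\prod_{i\le r} f_i^{\alpha_i},\qquad w^e=\prod_{i\le r} f_i^{\beta_i},
\]
with $y^{-1}=vw$. Let $\mathcal E$ be the set of $t\in\Q^r$ that are congruent modulo $\Z^r$ to $k\beta/e$ for some $k$ prime to $e$. Such a $t$ determines $k$ modulo $e$, and we put
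\[
\omega_t=vw^k\prod_{i\le r}f_i^{\,t_i-k\beta_i/e}\,dx=\prod_{i\le r}f_i^{\,\alpha_i/q+t_i}\,dx .
\]
Let $H(t)$ be the eigenspace containing the class of $\omega_t$. It depends only on $t$ modulo $\Z^r$. By the choice of $\sigma$ we have $\Phi H(t)=H(pt)$.

By a critical point we mean a zero of $\vartheta=\sum\alpha_i\,df_i/f_i$ on $U$. Let $\lambda=(\val f_i(x))_{i\le r}\in\Q^r$ be the valuation vector of a critical point $x$. Put $g_i=f_i/p^{\lambda_i}$ and $g_n=1$, and choose a basis $1,X_1,\dots,X_s$ of the $\OO$-module generated by the $g_i$. Each $g_i$ is an affine function of $X$ with integral coefficients, and $\bar g_i\ne0$ because $g_i(x)$ is a unit. The points of $U$ with valuation vector $\lambda$ are the integral points that reduce into $\bar U_\lambda=\{\prod\bar g_i\ne0\}$.

Let $A_\lambda$ be the coordinate ring of the zero scheme of $\bar\vartheta$ on $\bar U_\lambda$. If $\ell_i$ is the linear form obtained by homogenising $\bar g_i$, this scheme is defined by the identity of linear forms
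\begin{equation}\label{eq:crit}
\sum_{i=1}^n\frac{\alpha_i}{\ell_i(x)}\,\ell_i=0 .
\end{equation}

\begin{lemma}\label{lem:finite}
The algebra $A_\lambda$ has finite dimension.
\end{lemma}

\begin{proof}
Otherwise the closure of the zero scheme in $\PP^s$ meets the complement of $\bar U_\lambda$. So there is a solution $x=x^0+O(\tau)$ over $\F((\tau))$ for which $I=\{i:\ell_i(x^0)\ne0\}$ is nonempty and proper. Evaluate \eqref{eq:crit} at $x^0$ and set $\tau=0$. This gives $\sum_I\alpha_i=0$ in $\F$, a contradiction.
\end{proof}

For each zero of $\bar\vartheta$ on $\bar U_\lambda$ choose a lift $c$, and put $T=X-c$. The $g_i$ are units in $\OO[[T]]$. Let $D$ be the dagger polydisc $|T_j|\le\rho_0$, with $\rho_0<1$ close to $1$, and let $A_D$ be the corresponding local factor of $A_\lambda$. Let $\widetilde D\to D$ be the cover defined by $v$, and let $V_D\subset H^s_{\dR}(\widetilde D)$ be the eigenspace of $\mu_q$ spanned by the forms $Fv\,dx$. It is stable under $\Phi$, because $\sigma$ fixes $\mu_q$. The following computation is in the manner of Dwork.

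\begin{lemma}\label{lem:local}
The classes of $Fv\,dx$ with $F\in\OO[[T]]$ form a free $\OO$-lattice $L_D$ in $V_D$, and $F\mapsto\bar F$ induces an isomorphism $L_D/\mm L_D\cong A_D$. The polydisc $D$ contains exactly $\dim A_D$ critical points, counted with multiplicity.
\end{lemma}

\begin{proof}
Since $dv/v=\vartheta/q$, the space $V_D$ is the top cohomology of the overconvergent forms on $D$ with differential $\partial=q\,d+\vartheta\wedge$. The reduction $\bar\partial=\bar\vartheta\wedge$ defines a Koszul complex over $\F[[T]]$. By Lemma \ref{lem:finite} it is exact except in degree $s$, where the cokernel is $A_D$. Choose monomial $s$-forms giving a basis of $A_D$, and let $W$ be their span over $\OO$.

Call an operator admissible if it lowers the order of vanishing at $T=0$ by at most a constant. Let $\bar\Pi$ be the projection onto $\bar W$ along the image of $\bar\partial$ in degree $s$, and zero in lower degrees. It is admissible. In each lower degree choose a complement to the image of $\bar\partial$ compatible with the order filtration. Let $\bar h$ be the inverse of $\bar\partial$ from the images to these complements, extended by zero on the complements and on $\bar W$. It is admissible by the Artin--Rees lemma, and $\bar\partial\bar h+\bar h\bar\partial=1-\bar\Pi$.

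Lift the matrices of $\bar h$ and $\bar\Pi$ in the monomial basis by Teichm\"uller representatives. Choose $\pi\in\mm$ dividing $p$ such that the finitely many coefficients of the $g_i$ are Teichm\"uller representatives modulo $\pi$. Then $\OO/\pi$ is an $\F$-algebra over which $\partial$ becomes $\bar\partial$. Hence
\[
\partial h+h\partial=1-\Pi+R,
\]
where $R$ is admissible with entries in $\pi\OO$. On the Banach space of forms that are bounded on the open polydisc of radius $\rho$, the norm of $R$ is at most $|\pi|\rho^{-C}$ for a constant $C$. If $\rho_0$ is close to $1$, the geometric series thus inverts $1+R$ for all $\rho\in[\rho_0,1]$. The overconvergent forms are the union of these spaces for $\rho>\rho_0$.

For an $s$-form $\eta$, put $\eta'=(1+R)^{-1}\eta$. Then $\eta=\Pi\eta'+\partial h\eta'$. So $W$ spans the cokernel of $\partial$, and for integral $\eta$ the representative $\Pi\eta'$ lies in $W$ and reduces to $\bar\Pi\bar\eta$.

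It remains to show that $W$ injects into the cokernel. Otherwise $\eta=\partial\xi$ for some $\eta\in W$ with $\bar\eta\ne0$. Then $(1+R)\xi=\partial h\xi+h\eta$. Below degree $s$ the operator $1+R=\partial h+h\partial$ commutes with $\partial$, so $\eta=\partial(1+R)^{-1}h\eta$. Reducing, we find $\bar\eta$ in the image of $\bar\partial$, which is false.

The same argument with $\vartheta\wedge$ in place of $\partial$ proves the last assertion.
\end{proof}

Sum over all $\lambda$ and all $D$, and put
\[
V=\bigoplus V_D=\bigoplus_\lambda V_\lambda,\qquad L=\bigoplus L_D,\qquad A=L/\mm L=\bigoplus_\lambda A_\lambda .
\]
These spaces are graded by $\lambda\in\Q^r$. Each critical point lies in exactly one $D$, so Lemmas \ref{lem:dim} and \ref{lem:local} give $\dim V=\dim A=m$. We regard $\bar g_i$ as a unit of the algebra $A$, write $\bar g^\nu=\prod_{i\le r}\bar g_i^{\nu_i}$, and put $S=\{0,\dots,m\}^r$.

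\begin{lemma}\label{lem:scalar}
For each $\lambda$, the components of the $\bar g^\nu$, $\nu\in S$, span $A_\lambda$. Let $f\in A^\times$, and let $Z$ be a homogeneous linear endomorphism of $A$ for which all $f\bar g^\nu$, $\nu\in S$, are eigenvectors. Then $Z$ is a scalar.
\end{lemma}

\begin{proof}
The algebra $A_\lambda$ has dimension at most $m$ and is generated by the $\bar g_i$. So it is already spanned by the $\bar g^\nu$ with $\nu\in S'=\{0,\dots,m-1\}^r$.

For the second assertion we may conjugate by $f$ and assume $f=1$. If $Z$ has nonzero degree, it is nilpotent. It then kills the $\bar g^\nu$, hence their components, and so $Z=0$.

Let $Z$ have degree zero, and fix $\nu\in S'$. Let $I$ be the set of $i\le n$ for which $\bar g^\nu\bar g_i$ has the same eigenvalue as $\bar g^\nu$. It contains $n$. Some polynomial $Q$ in $Z$ fixes $\bar g^\nu\bar g_i$ for $i\in I$ and kills it for $i\notin I$. Let $x\in A^{s+1}$ be the tautological vector, with $\ell_i(x)=\bar g_i$, and apply $Q$ to the coordinates of $\bar g^\nu x$. Evaluating \eqref{eq:crit} at the resulting vector gives $\bar g^\nu\sum_I\alpha_i=0$. Therefore $I=\{1,\dots,n\}$. It follows that all $\bar g^\nu$ with $\nu\in S'$ have the same eigenvalue. Their components have this eigenvalue too, and they span $A$.
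\end{proof}

The cover defined by $w$ splits over each $D$. To fix a splitting, write $g_i=\gamma_i^e\eta_i$ on $D$, where $\gamma_i$ is a root of unity of order prime to $p$ and $\eta_i(0)\equiv1\pmod\mm$. The binomial series defines $\eta_i^b\in\OO[[T]]$ for $b\in\Z_p$. Setting
\[
w=\prod_{i\le r}\big(p^{\lambda_i/e}\gamma_i\eta_i^{1/e}\big)^{\beta_i}
\]
gives a morphism $\widetilde D\to Y\subset\overline Y$. Pulling back along these morphisms, we get a map $\res\colon H(t)\to V$ for every $t\in\mathcal E$. By functoriality,
\begin{equation}\label{eq:equivariant}
\res\circ\,\Phi=\Phi\circ\res .
\end{equation}
The essential point is that the space $V$ and its operator $\Phi$ do not depend on $t$.

Let $\Lambda(t)$ act on $V_\lambda$ by $p^{\langle\lambda,t\rangle}$, and let $\Delta(t)$ act on $V_D$ by $\prod\gamma_i^{et_i}$. For a family $F=(F_D)$ of integral power series, write $[F]\in L$ for the class of $(F_Dv\,dx)_D$. Then, for $t\in\mathcal E$ and $\nu\in\Z^r$,
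\begin{equation}\label{eq:res}
\res(\omega_{t+\nu})=\Lambda(t+\nu)\,\Delta(t)\,[\eta^tg^\nu].
\end{equation}

\begin{lemma}\label{lem:iso}
The map $\res\colon H(t)\to V$ is an isomorphism.
\end{lemma}

\begin{proof}
Both sides have dimension $m$. Suppose that a nonzero linear form $\psi=\sum\psi_\lambda$ kills the image, and let $\|\psi_\lambda\|$ be the norm of $\psi_\lambda$ on $L$. Choose $\nu\in\Z^r$ far out in a generic direction. Then one and the same $\lambda$ strictly maximises $|p^{\langle\lambda,t+\nu+\nu'\rangle}|\,\|\psi_\lambda\|$ for all $\nu'\in S$. By Lemma \ref{lem:scalar}, the norm of this $\psi_\lambda$ is attained at $\Delta(t)[\eta^tg^{\nu+\nu'}]$ for some $\nu'\in S$. By \eqref{eq:res}, $\psi$ does not kill $\res(\omega_{t+\nu+\nu'})$, a contradiction.
\end{proof}

In particular, $\Phi$ is bijective on $V$.

\subsection{Proof of Theorem \ref{thm:irred}}

We may assume $m\ge2$. Since $G$ is reductive and defined over $\Q$, it is enough to find one $t\in\mathcal E$ such that $\mathcal R$ acts on $H(t)$ by scalars. By Lemmas \ref{lem:line} and \ref{lem:motivic}, the class of $\omega_t$ is an eigenvector of $\mathcal R$ whenever $t\in\mathcal E$ lies in the open set
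\[
\Omega'=\{(-\theta_i-\alpha_i/q)_{i\le r}:\theta\in\Omega\}\subset\R^r .
\]
We shall transport $M=m^2-1$ such eigenvectors to a single eigenspace by powers of $\Phi$. The admissible $t$ will fill a cube whose position depends on the arrangement, but whose size does not.

\emph{Step 1: the constants.} The Lie algebra $\fsl(V)$ is graded by the differences $\chi=\lambda-\lambda'$, of which there are at most $m^2$. We write $Z_\chi$ for the components of $Z$, so that
\begin{equation}\label{eq:weights}
\Lambda(t)Z\Lambda(t)^{-1}=\sum_\chi p^{\langle\chi,t\rangle}Z_\chi .
\end{equation}
There is $\epsilon\in(0,1)$, depending only on $n$, with the following property. For any $m^{4M}$ affine hyperplanes in $\R^{rM}$, there are open cubes $B_1,\dots,B_M\subset\Omega'$ of side $\epsilon$ whose product meets none of them. Indeed, if a fixed cube is divided into $K^{rM}$ equal cubes, a hyperplane meets only $O(K^{rM-1})$ of these. Fix $J$ with $\epsilon p^J\ge m+3$.

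\emph{Step 2: the dominant term.} Using any basis of $\fsl(V)$, define
\[
\delta(Z_1,\dots,Z_M)=\det\big(\Phi^{-lJ}Z_l\Phi^{lJ}\big)_{1\le l\le M},\qquad Z_l\in\fsl(V).
\]
This function is not identically zero, and it is $\sigma^{-lJ}$-semilinear in $Z_l$. For $\boldsymbol\chi=(\chi_1,\dots,\chi_M)$, let $b(\boldsymbol\chi)\in\Q\cup\{\infty\}$ be the least valuation of $\delta$ on $\prod_l\fsl(L)_{\chi_l}$. For finite $b(\boldsymbol\chi)$, the affine functions
\begin{equation}\label{eq:affine}
b(\boldsymbol\chi)+\sum_l\langle\chi_l,t_l\rangle
\end{equation}
of $(t_1,\dots,t_M)\in\R^{rM}$ are distinct, and there are at most $m^{2M}$ of them. Choose the $B_l$ so that no two of these functions agree anywhere on $\prod B_l$. Then a single $\boldsymbol\chi^*$ strictly minimises \eqref{eq:affine} on the whole product. Reducing $p^{-b(\boldsymbol\chi^*)}\delta$ gives a nonzero function
\[
\bar\delta\colon\prod_l\fsl(A)_{\chi^*_l}\to\F,
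\]
semilinear in each variable. We extend it to $\fsl(A)^M$ by first taking components.

\emph{Step 3: the choice of $t$.} We construct vectors $\nu_l\in\Z^r$, operators
\[
\bar Z_l=\bar g^{-\nu_l}\otimes\bar\xi_l\in\fsl(A),\qquad \bar\xi_l\in A^\vee,\quad\bar\xi_l(\bar g^{-\nu_l})=0,
\]
and nested cubes $C_l=p^{-lJ}(B_l+\nu_l)$, such that $\bar\delta(\bar Z_1,\dots,\bar Z_l,\,\cdot\,,\dots,\cdot\,)$ is not identically zero. Start with any cube $C_0$ of side $\epsilon$.

At stage $l$, the cube $p^{lJ}C_{l-1}$ has side at least $m+3$. So there is $\nu\in\Z^r$ with
\[
B_l+\nu-\nu'\subset p^{lJ}C_{l-1}\qquad\text{for all }\nu'\in S.
\]
Fix the variables after the $l$-th so that $\bar\delta(\bar Z_1,\dots,\bar Z_{l-1},\,\cdot\,,\dots)$ is a nonzero semilinear form in the $l$-th variable. Its kernel is that of $\tr(Z\,\cdot\,)$ for some non-scalar endomorphism $Z$ of $A$ of degree $-\chi_l^*$. By Lemma \ref{lem:scalar}, there is $\nu'\in S$ such that $\bar g^{-\nu+\nu'}$ is not an eigenvector of $Z$. Put $\nu_l=\nu-\nu'$, and choose $\bar\xi_l$ that vanishes at $\bar g^{-\nu_l}$ but not at $Z\bar g^{-\nu_l}$. Then $\tr(Z\bar Z_l)\ne0$, as required.

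In the end $\bar\delta(\bar Z_1,\dots,\bar Z_M)\ne0$. The cube $C_M$ has side $\epsilon p^{-MJ}$, which is bounded below in terms of $n$ and $p$. Modulo $e$, the vector $\beta$ is a unit multiple of $(a_i)_{i\le r}$. If $N$ is large in terms of $n$ and $p$, then (ii) and Lemma \ref{lem:equi} provide $t\in\mathcal E\cap C_M$. We put
\[
t_l=p^{lJ}t-\nu_l\in\mathcal E\cap B_l .
\]

\emph{Step 4: conclusion.} Let $u\in\mathcal R$. Transport its restriction to $H(t)$ to $V$ by Lemma \ref{lem:iso}, and put
\[
\tilde u=\Delta(t)^{-1}\circ\res\circ\,u\circ\res^{-1}\circ\,\Delta(t).
\]
Fix $l$ and write $j=lJ$. The operator $\Phi^ju\Phi^{-j}$ lies in $\mathcal R$, so the class of $\omega_{t_l}$ in $H(p^jt)$ is an eigenvector of it. By \eqref{eq:res},
\[
\res(\omega_{t_l})=\Delta(p^jt)\,\Lambda(t_l)\,v_l,\qquad v_l=[\eta^{p^jt}g^{-\nu_l}]\in L .
\]
Since $\Phi$ preserves each $V_D$ and $\sigma\gamma_i=\gamma_i^p$, we have $\Delta(p^jt)=\Phi^j\Delta(t)\Phi^{-j}$. With \eqref{eq:equivariant}, this shows that $\Lambda(t_l)v_l$ is an eigenvector of $\Phi^j\tilde u\Phi^{-j}$.

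The image of $\eta^t$ in $A$ is unipotent, and $p^j\ge m$. Hence $\bar v_l=\bar g^{-\nu_l}$. As this is nonzero, $\bar\xi_l$ has a lift $\xi_l\in L^\vee$ with $\xi_l(v_l)=0$. Put
\[
Z_l=v_l\otimes\xi_l\in\fsl(L),\qquad Z_l'=\Lambda(t_l)Z_l\Lambda(t_l)^{-1}.
\]
The eigenvector property gives $\tr(\Phi^j\tilde u\Phi^{-j}Z'_l)=0$, that is,
\begin{equation}\label{eq:trace}
\tr\big(\tilde u\cdot\Phi^{-lJ}Z'_l\Phi^{lJ}\big)=0\qquad(1\le l\le M).
\end{equation}

Now expand $\delta(Z_1',\dots,Z_M')$ by \eqref{eq:weights}. The term belonging to $\boldsymbol\chi$ has valuation at least \eqref{eq:affine}. For $\boldsymbol\chi^*$ equality holds, because $Z_l$ reduces to $\bar Z_l$. By Step 2, this term has smaller valuation than all the others, so the sum is nonzero. The operators $\Phi^{-lJ}Z_l'\Phi^{lJ}$ therefore form a basis of $\fsl(V)$. By \eqref{eq:trace}, $\tilde u$ is a scalar, and hence so is $u$ on $H(t)$. \hfill$\Box$

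\subsection{Proof of Theorem \ref{thm:main}}

Take $N$ large enough for Theorem \ref{thm:irred} and Proposition \ref{prop:big}. Part (1) follows by applying the proposition to $G'=G$.

For part (2), let $G'$ be the Mumford--Tate group of $P$. Its commutant consists of the rational endomorphisms of $P$. These are algebraic correspondences, so they commute with $G$. By Theorem \ref{thm:irred}, those that also commute with $\mu_d$ act by scalars on each $H_k$. Hence the reductive group $G'$ acts irreducibly on each $H_k$, and Proposition \ref{prop:big} gives $G'\supset\SU$. Thus $G'$ contains the connected monodromy group at every point of the family, and the Hodge locus is empty.

Since $G'\supset\SU$, the $G'$-modules $H_k$ and $H_{k'}$ can be isomorphic only if $k'=\pm k$. If $H_k\cong H_{-k}$ for one $k$, then by conjugation this holds for all $k$. But by Lemmas \ref{lem:equi} and \ref{lem:walls}, some $H_k$ has a single Hodge type, and then $H_{-k}$ has the opposite one. So the $H_k$ are irreducible and pairwise non-isomorphic, and the commutant of $G'$ is the field $E$. Therefore $P$ is simple. Its endomorphism ring is an order of $E$ containing $\Z[\zeta_d]$, so it equals $\Z[\zeta_d]$. \hfill$\Box$

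\begin{thebibliography}{99}

\bibitem{An} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES \textbf{83} (1996), 5--49.

\bibitem{BBU} G. Baldi, G. Binyamini and D. Urbanik, \emph{Algebraic Hodge generic points are dense}, arXiv:2606.08882.

\bibitem{BKU} G. Baldi, B. Klingler and E. Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. \textbf{235} (2024), 441--487.

\bibitem{CT} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. \textbf{162} (2013), 2301--2344.

\bibitem{CN} P. Colmez and W. Nizio{\l}, \emph{On $p$-adic comparison theorems for rigid analytic varieties, I}, M\"unster J. Math. \textbf{13} (2020), 445--507; arXiv:1905.04721.

\bibitem{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986), 5--89.

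\bibitem{DO} B. Dwork and A. Ogus, \emph{Canonical liftings of Jacobians}, Compositio Math. \textbf{58} (1986), 111--131.

\bibitem{ESV} H. Esnault, V. Schechtman and E. Viehweg, \emph{Cohomology of local systems on the complement of hyperplanes}, Invent. Math. \textbf{109} (1992), 557--561.

\bibitem{Fe} R. Fedorov, \emph{Variations of Hodge structures for hypergeometric differential operators and parabolic Higgs bundles}, Int. Math. Res. Not. (2018), no.~18, 5583--5608.

\bibitem{GK} E. Grosse-Kl\"onne, \emph{Frobenius and monodromy operators in rigid analysis, and Drinfel'd's symmetric space}, J. Algebraic Geom. \textbf{14} (2005), 391--437.

\bibitem{Ka} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, Princeton University Press, 1990.

\bibitem{Ma} M. Matignon, \emph{Vers un algorithme pour la r\'eduction stable des rev\^etements $p$-cycliques de la droite projective sur un corps $p$-adique}, Math. Ann. \textbf{325} (2003), 323--354.

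\bibitem{MP} D. Maulik and B. Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. \textbf{161} (2012), 2167--2206.

\bibitem{Mo} B. Moonen, \emph{Special subvarieties arising from families of cyclic covers of the projective line}, Doc. Math. \textbf{15} (2010), 793--819.

\bibitem{MW} \emph{Mordell--Weil groups over unramified abelian extensions of function fields}, preprint, arXiv:2612.22835.

\bibitem{OA} OpenAI, \emph{Effective Zilber--Pink for mixed Shimura varieties}, preprint, December 2026, github.com/openai/math.

\bibitem{OT} P. Orlik and H. Terao, \emph{The number of critical points of a product of powers of linear functions}, Invent. Math. \textbf{120} (1995), 1--14.

\bibitem{Ri} K. A. Ribet, \emph{Hodge classes on certain types of abelian varieties}, Amer. J. Math. \textbf{105} (1983), 523--538.

\bibitem{Se} J.-P. Serre, \emph{Sur les groupes de Galois attach\'es aux groupes $p$-divisibles}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967, 118--131.

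\bibitem{XZ} J. Xue and Yu. G. Zarhin, \emph{Hodge groups of certain superelliptic Jacobians}, Math. Res. Lett. \textbf{17} (2010), 371--388.

\bibitem{Za} Yu. G. Zarhin, \emph{The endomorphism rings of Jacobians of cyclic covers of the projective line}, Math. Proc. Cambridge Philos. Soc. \textbf{136} (2004), 257--267.

\end{thebibliography}

\end{document}
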